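\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\NUE}{\mathrm{NUE}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\ul}{\underline}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\title[Non-ergodic directions in affine submanifolds]{Hausdorff dimension of the sets of non-ergodic directions in affine invariant submanifolds}
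\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hausdorff dimension of the set of non-ergodic directions of a typical translation surface in an arbitrary affine invariant submanifold. It is $1/2$, except in some submanifolds of rank one, where all minimal directions are uniquely ergodic. In particular, the constant of Masur and Smillie equals $1/2$ for every component of every stratum of Abelian differentials in genus at least two.
\end{abstract}

\maketitle

\section{Introduction}
A non-zero holomorphic $1$-form on a compact Riemann surface defines a translation surface $M$. The forms with zeros of prescribed orders $\ul{k}$ make up a stratum $\H(\ul{k})$, on which $\GL^+(2,\R)$ acts. By \cite{EM,EMM}, an orbit closure $\Mm$ of this action is an {\em affine invariant submanifold}: in period coordinates, it is modeled on $V\otimes\C$ for some subspace $V\subset H^1(M,\Sigma;\R)$, where $\Sigma$ is the set of zeros. The Lebesgue measure $\vol$ of $\Mm$ induces an ergodic $\SL(2,\R)$-invariant probability measure $\mu$ on the unit area locus $\Mm_1$. The {\em rank} of $\Mm$ is half the dimension of the image of $V$ in $H^1(M;\R)$.

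The straight line flow on $M$ is minimal in all but countably many directions. Let $\NUE(M)$ be the set of minimal directions that are not uniquely ergodic, and let $\NE(M)\subset\NUE(M)$ consist of those in which the area measure is not ergodic. These sets have measure zero \cite{KMS}, and Masur \cite{Ma} proved that
\begin{equation}\label{eq:masur}
\dim \NUE(M)\leq 1/2 \quad \text{for every } M,
\end{equation}
where $\dim$ is the Hausdorff dimension. Masur and Smillie \cite{MS} showed that, in each component of a stratum in genus at least two, the dimension is almost everywhere equal to a positive constant. Their argument does not give its value.

The value $1/2$ was first obtained by Cheung \cite{Ch}, for certain double covers of tori. In that family of covers the dimension is always $0$ or $1/2$, and both values occur \cite{CHM}. Athreya and Chaika \cite{AC} proved that the Masur--Smillie constant of $\H(2)$ is $1/2$, and Chaika and Masur \cite{CM} treated the hyperelliptic components. See also the recent preprint \cite{Wei} on $\H(1,1)$. To our knowledge, the constant has remained unknown for the other components, and there is no general result for affine submanifolds.

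It was for this problem that Masur and Smillie estimated the volume of the set of surfaces with several small saddle connections. Such estimates are now available in every affine submanifold: after a weaker bound of Avila, Matheus and Yoccoz \cite{AMY}, the sharp one was proved by Nguyen \cite{Ng} in rank one, and by Dozier \cite{Do} in general. In this paper we return to the original problem, and solve it for all affine submanifolds.

We write $|E|$ for the area of a set $E$, and we call a surface {\em doubly periodic} if its horizontal and vertical directions are both periodic.

\begin{Definition}\label{def:sep}
A rank one affine submanifold $\Mm$ is {\em separating} if there exist doubly periodic surfaces $M_n\in\Mm_1$ whose horizontal and vertical cylinders have uniformly bounded circumferences, unions $E_n$ of horizontal cylinders of $M_n$, and unions $E'_n$ of vertical cylinders of $M_n$, such that $|E_n\triangle E'_n|\to 0$ and $|E_n|$ tends to a limit in $(0,1)$.
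\end{Definition}

Informally, this says that surfaces of $\Mm$ can degenerate to a disconnected surface while no closed geodesic becomes short.

\begin{Theorem}\label{thm:main}
Let $\Mm$ be an affine invariant submanifold.
\begin{itemize}
\item[(a)] Assume that $\Mm$ has rank at least two, or that it has rank one and is separating. Then for $\mu$-almost every $M$ and every non-empty open arc $I$ of directions,
$$
\dim (\NE(M)\cap I)=\dim(\NUE(M)\cap I)=\frac12 .
$$
\item[(b)] Assume that $\Mm$ has rank one and is not separating. Then $\NUE(M)=\varnothing$ for every $M\in\Mm$.
\end{itemize}
\end{Theorem}

Thus one minimal non-uniquely ergodic direction, on one surface of $\Mm$, forces the dimension to be $1/2$ almost everywhere in $\Mm$. Both cases occur in rank one. Closed orbits fall under (b) by \cite{Ve89}, and so do the loci of branched covers studied in \cite{SW}. The eigenform loci in $\H(1,1)$ fall under (a) by \cite{ChM}. Since a stratum in genus $g$ has rank $g$, we get

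\begin{Corollary}\label{cor:strata}
The Masur--Smillie constant of every component of every stratum of Abelian differentials in genus at least two is $1/2$.
\end{Corollary}

As in \cite{MS,Ch}, we obtain non-ergodic directions as limits of directions carrying invariant subsurfaces that change by summable amounts of area, and we bound the dimension by arranging these directions in a tree. Unlike these works, we do not construct the branches of the tree by hand. We show that if a positive measure set of surfaces carries {\em one} sequence of such subsurfaces, possibly with repetitions, and with very weak bounds on lengths, then recurrence of the horocycle flow supplies enough branches to reach dimension $1/2$ (Theorem~\ref{thm:crit}).

In rank at least two, we find such a sequence by filling a minimal component with parallel cylinders. This uses Wright's cylinder deformations and the estimate on small saddle connections (Proposition~\ref{prop:fill}). In rank one we use the finiteness results of \cite{Ng} (Propositions~\ref{prop:sep} and \ref{prop:nonsep}). In the appendices we draw consequences for interval exchanges and for strata of quadratic differentials.

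\section{Preliminaries on affine submanifolds}\label{sec:prelim}
\subsection{Notation}
We pass to a finite cover of the stratum which is a manifold, and we regard $\Mm$ as an abstract manifold immersed in it. Set $d=\dim V$, $G=\SL(2,\R)$, and
$$
a_t=\begin{pmatrix} e^{-t}&0\\0&e^{t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
$$
The determinant of $w,w'\in\R^2$ is written $w\times w'$. Cylinders are open and maximal. An oriented cylinder $C$ has a holonomy vector $\hol(C)$ and a circumference $\ell(C)$. The {\em systole} of a surface is the length of its shortest saddle connection. The letter $c$ denotes positive constants which may change from line to line.

If we cut $M$ along all its saddle connections in a given direction, we obtain the {\em components} of this direction. Each is a cylinder or a minimal component of the flow. The numbers of components and of saddle connections in a direction are bounded in terms of the stratum.

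Two relative cycles are {\em $\Mm$-parallel} if they define proportional linear forms on $V$. This relation persists along paths in $\Mm$. We call $M$ {\em generic} if any two parallel saddle connections of $M$ are $\Mm$-parallel. Non-generic surfaces lie in a countable union of proper real algebraic subsets of period charts, so almost every surface is generic.

\subsection{Cylinders and small saddle connections}
We will use the following results.
\begin{itemize}
\item[(F1)] (Siegel--Veech formula \cite{Ve98,EMa}) There is $c<\infty$ such that $\int\sum_C f(\hol(C))\,d\mu=c\int_{\R^2}f$ for every Borel function $f\geq0$, the sum being over oriented cylinders.
\item[(F2)] (Vorobets \cite{Vo}) Every unit area translation surface, with or without marked points, has a cylinder of circumference at most $c$ and area at least $1/c$. Here $c$ depends only on the total angle at the singular and marked points.
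\item[(F3)] (Wright \cite{Wr}) If $M\in\Mm$ is generic, then shearing and stretching simultaneously all the cylinders of $M$ in a given direction yields a path in $\Mm$.
\item[(F4)] (Mirzakhani--Wright \cite[Th.~1.4]{MW}) The ratios of circumferences of $\Mm$-parallel cylinders belong to a finite set.
\item[(F5)] (Dozier \cite[Th.~1.1]{Do}) The set of surfaces in $\Mm_1$ with two non-parallel saddle connections of lengths at most $\eps_1$ and $\eps_2$ has measure at most $c\,\eps_1^2\eps_2^2$.
\item[(F6)] If $R\geq 2$, a unit area surface with systole at least $1/R$ has at most $R^c$ cylinders of circumference at most $2R$.
\end{itemize}
The last fact is elementary. The Delaunay triangles of such a surface have sides and heights between $R^{-c}$ and $R^c$ (see \cite{MS}). Hence a core curve crosses each edge at most $R^{c}$ times, and these intersection numbers determine its homotopy class.

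\begin{Lemma}[see \cite{Wr}]\label{lm:nonper}
If $\Mm$ has rank at least two, a generic surface of $\Mm$ has no periodic direction.
\end{Lemma}
\begin{proof}
Let $M$ be generic and horizontally periodic, and let $\gamma$ be a horizontal core curve. A class in $V$ that vanishes on $\gamma$ vanishes on all horizontal saddle connections, so it is a combination of the classes dual to the horizontal core curves. The image of $V$ in absolute cohomology is symplectic, and we have found an isotropic hyperplane in it. Hence its dimension is two.
\end{proof}

\section{A criterion for dimension $1/2$}\label{sec:crit}
\subsection{Statement of the criterion}
\begin{Definition}
A {\em node} on $M\in\Mm_1$ is a pair $\nn=(C,E)$, where $C$ is an oriented cylinder and $E$ is a union of components of the direction of $C$. We set $w(\nn)=\hol(C)$. An {\em edge} is an ordered pair of non-parallel nodes on the same surface.

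A sequence of nodes $\nn_k=(C_k,E_k)$ on $M$, with $w_k=w(\nn_k)$, is an {\em admissible walk} if
\begin{itemize}
\item[(W1)] $\sum_k|E_k\triangle E_{k+1}|<\infty$ and $0<\lim_k|E_k|<1$,
\item[(W2)] there is $A>0$ such that $|w_k|\leq e^{k^A}$ and $|w_k\times w_{k+1}|\geq e^{-k^A}$ for all large $k$.
\end{itemize}
\end{Definition}

A walk may visit the same node many times, and its directions need not converge.

\begin{Theorem}\label{thm:crit}
Assume that the surfaces carrying an admissible walk form a set of positive measure in $\Mm_1$. Then $\dim(\NE(M)\cap I)\geq 1/2$ for almost every $M$ and every non-empty open arc $I$.
\end{Theorem}

\subsection{A measure on the space of edges}
Equip the space of surfaces with a node, and the space of surfaces with an edge, with the product of $\mu$ and the counting measure. Both measures are $G$-invariant.

Let $\X$ be the set of pairs $(M,\nn)$ with $w(\nn)=(1,0)$. The first measure disintegrates over the equivariant map $w$ as $dw\otimes m$, where $m$ is a $u_s$-invariant measure on $\X$. By (F1), $m$ is finite.

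Each $G$-orbit of edges has a unique representative $(M,\nn,\nn')$ with $w(\nn)=(1,0)$ and $w(\nn')$ vertical. Let $\Y$ be the set of these representatives, and write $[\nn,\nn']\in\Y$ for the representative of an edge. The space of edges is $G\times\Y$, and its measure is $dg\otimes\lambda$ for some $\sigma$-finite measure $\lambda$ on $\Y$. We normalize the Haar measure by $dg=dw\,ds$, where $w=g(1,0)$ and $s$ parametrizes the stabilizer $\{u_s\}$.

If $(M,\nn)\in\X$ and $w(\nn')=(p,q)$ with $q\neq0$, we call $s=p/q$ the {\em slope} of $\nn'$. Comparing the two disintegrations, we see that
\begin{equation}\label{eq:palm}
(M,\nn,\nn')\mapsto([\nn,\nn'],s) \ \text{ is a bijection onto $\Y\times\R$ sending }\ m\otimes\text{counting}\ \text{ to }\ \lambda\otimes ds .
\end{equation}
For three nodes with holonomies $w,w',w''$, the difference of the slopes of the last two, seen from the first, is $G$-invariant:
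\begin{equation}\label{eq:slope}
s''-s'=\frac{w''\times w'}{(w\times w')(w\times w'')}.
\end{equation}

For $R\geq2$, let $\Y(R)$ be the set of $(M,\nn,\nn')\in\Y$ such that $1/R\leq|w(\nn')|\leq R$ and the systole of $M$ is at least $1/R$. Let $Z\subset\Y(R)$ be measurable. Given $[\nn,\nn']\in Z$, list the nodes $\nn''$ such that $[\nn,\nn'']\in Z$ by increasing slope, breaking ties with a fixed Borel order on $\Y$.

\begin{Lemma}\label{lm:return}
\hfill
\begin{itemize}
\item[(a)] At most $R^c$ nodes of the list have their slope in a given interval of length one.
\item[(b)] For $\lambda$-almost every element of $Z$, the list is infinite in both directions. The map $T_Z:Z\to Z$ that replaces $\nn'$ by the next node of the list preserves $\lambda|_Z$. The corresponding increase of the slope has integral at most $m(\X)$ over $Z$.
\end{itemize}
\end{Lemma}
\begin{proof}
Make one of the nodes considered in (a) vertical. The others then have length at most $2R$, and (F6) applies.

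Since $m$ is finite, the first assertion of (b) is Poincar\'e recurrence for $u_s$. Passing to the next node is then a bijection in almost every fiber over $\X$, so it preserves $m\otimes\text{counting}$. In the coordinates \eqref{eq:palm} it reads $(e,s)\mapsto(T_Ze,s+\mathrm{gap}(e))$. Hence $T_Z$ preserves $\lambda|_Z$. Finally, the set $\{(e,s):e\in Z,\ -\mathrm{gap}(e)<s\leq0\}$ has measure $\int_Z\mathrm{gap}\,d\lambda$, and it meets each fiber over $\X$ at most once.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}
\begin{proof}
{\em Step 1: the laws of the edges.} Choose the walk $(\nn_k)$ as a measurable function of $M$. Let $B$ be a compact set of positive measure on which the sum in (W1) is bounded and (W2) holds uniformly. Draw $M$ from $B$ according to $\mu|_B/\mu(B)$, and let $\pi_k$ be the law of $[\nn_k,\nn_{k+1}]$.

The matrix taking $[\nn_k,\nn_{k+1}]$ to the edge $(\nn_k,\nn_{k+1})$ has columns $w_k$ and $w_{k+1}/(w_k\times w_{k+1})$. If its norm is at most $R$ on $B$, then $\pi_k\leq\mu(B)^{-1}\mathrm{Haar}\{\|g\|\leq R\}\,\lambda\leq cR^2\lambda$. Therefore, after increasing $A$ and setting $R_k=e^{k^A}$, the following hold for all large $k$:
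\begin{itemize}
\item[(i)] $|w_k|\leq R_k$ and $[\nn_k,\nn_{k+1}]\in\Y(R_k)$,
\item[(ii)] $\pi_k=\rho_k\lambda$, where $\rho_k\leq R_k$ and $\rho_k$ vanishes outside $\Y(R_k)$,
\item[(iii)] seen from $\nn_k$, the slopes of $\nn_{k-1}$ and $\nn_{k+1}$ differ by at most $R_k$.
\end{itemize}
Set $N_k=\lceil R_k^{\,k}\rceil$, and fix a large integer $k_0$.

\medskip

{\em Step 2: a random walk with the same laws.} We construct random nodes $\mm_k$, $k\geq k_0$, on the same surface $M$, such that $[\mm_k,\mm_{k+1}]$ has law $\pi_k$. Start with $\mm_{k_0}=\nn_{k_0}$ and $\mm_{k_0+1}=\nn_{k_0+1}$. Let $k>k_0$, and assume that $[\mm_{k-1},\mm_k]$ has law $\pi_{k-1}$. We make three choices, each with fresh randomness.
\begin{enumerate}
\item The conditional law of $\nn_{k+1}$ given $[\nn_{k-1},\nn_k]=e$ is a probability on the nodes of the representative $e$. Take $e=[\mm_{k-1},\mm_k]$, transport this probability to $M$, and draw a node $\mm^*$ from it. Then $[\mm_k,\mm^*]$ has law $\pi_k$, and (iii) holds for $(\mm_{k-1},\mm_k,\mm^*)$.
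\item Draw $\xi$ uniformly between $0$ and $\rho_k([\mm_k,\mm^*])$, and set $Z=\{\rho_k>\xi\}$. The pair $([\mm_k,\mm^*],\xi)$ has law $\lambda\otimes d\xi$, restricted to the region under the graph of $\rho_k$.
\item Draw an integer $j$ uniformly in $[N_k,2N_k)$. Let $\mm_{k+1}$ be the $j$-th node after $\mm^*$ in the list defined by $\mm_k$ and $Z$.
\end{enumerate}
Given $\xi$, the element $[\mm_k,\mm^*]$ is uniformly distributed in $Z$, and $[\mm_k,\mm_{k+1}]$ is its image under $T_Z^j$. So $[\mm_k,\mm_{k+1}]$ has law $\pi_k$, by Lemma~\ref{lm:return}(b).

Let $\sigma_k$ be the slope of $\mm_{k+1}$ minus that of $\mm^*$, seen from $\mm_k$. Lemma~\ref{lm:return} gives
$$
\sigma_k\geq N_kR_k^{-c}-1,\qquad \mathbb{E}(\sigma_k)\leq\int_0^{R_k}2N_k\,m(\X)\,d\xi=2m(\X)N_kR_k .
$$
We call an outcome {\em good} if $\sigma_k\leq N_kR_k^2$ for all $k>k_0$, and if it has the almost sure properties just listed. By Markov's inequality, good outcomes have probability at least $1/2$ when $k_0$ is large.

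\medskip

{\em Step 3: the limit direction.} Set $v_k=w(\mm_k)$ and $q_k=v_k\times v_{k+1}$. Let $s_k$ be the slope of $\mm_{k+1}$ minus that of $\mm_{k-1}$, seen from $\mm_k$. Then
$$
v_{k+1}=q_ks_k\,v_k-\frac{q_k}{q_{k-1}}\,v_{k-1}.
$$
For a good outcome we have $|q_k|=R_k^{O(1)}$ and $s_k=N_kR_k^{O(1)}$. As $N_k$ dominates any fixed power of $R_k$, induction gives $|v_{k+1}|=N_kR_k^{O(1)}|v_k|$. Hence
\begin{equation}\label{eq:length}
\log|v_{k+1}|=S_k+O(k^{A+1}),\qquad\text{where } S_k=\sum_{k_0<i\leq k}\log N_i ,
\end{equation}
and $S_k$ is of order $k^{A+2}$. The lines $\R v_k$ and $\R v_{k+1}$ make an angle comparable to $|q_k|/(|v_k||v_{k+1}|)$. So these lines converge to a direction $\theta$, and
\begin{equation}\label{eq:angle}
\angle(v_{k+1},\theta)\leq\frac{R_k^{O(1)}}{N_{k+1}|v_{k+1}|^2}.
\end{equation}

Let $E'_k$ be the set attached to $\mm_k$. The numbers $|E'_k|$ and $|E'_k\triangle E'_{k+1}|$ depend only on $[\mm_k,\mm_{k+1}]$, so they have the same laws as $|E_k|$ and $|E_k\triangle E_{k+1}|$. In particular, $\sum_k|E'_k\triangle E'_{k+1}|$ has finite expectation. Almost surely, the indicator functions of the $E'_k$ converge in $L^2(M)$ to that of a set $E$. The area $|E|$ has the same law as $\lim|E_k|$, so $0<|E|<1$.

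For a fixed time, the unitary operator of $L^2(M)$ defined by the straight line flow is strongly continuous in the direction. Since $E'_k$ is invariant in the direction of $v_k$, the set $E$ is invariant in the direction $\theta$. Thus $\theta$ is almost surely non-ergodic, on the set of good outcomes.

\medskip

{\em Step 4: the dimension.} Let $\nu_M$ be the conditional law of $\theta$ given $M$, restricted to good outcomes. It is non-zero for a set of $M$ of positive measure.

Consider two good outcomes that agree until the choice of $j$ at step $k$. Let $v,\tilde v$ be the two values of $v_{k+1}$, and assume that their slopes differ by at least $1$. By \eqref{eq:slope}, $|v\times\tilde v|\geq R_k^{-2}$, and we know that $|v|/|\tilde v|=R_k^{O(1)}$. By \eqref{eq:angle}, the two limit directions differ by at least $R_k^{-2}/(2|v||\tilde v|)$. By \eqref{eq:length}, this is at least
$$
r_k=\exp(-2S_k-ck^{A+1}).
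$$

Let $I$ be an arc with $r_{n+1}\leq|I|<r_n$, and let $k_0<k\leq n$. Given all previous choices, the values of $j$ at step $k$ that can lead to a good outcome with $\theta\in I$ have slopes within $1$ of each other. By Lemma~\ref{lm:return}(a), there are at most $R_k^c$ of them, out of $N_k$. Therefore
$$
\nu_M(I)\leq\prod_{k_0<k\leq n}\frac{R_k^c}{N_k}=\exp\left(-S_n+O(n^{A+1})\right)\leq|I|^{1/2-o(1)}.
$$
In particular $\nu_M$ has no atoms, so it is carried by minimal directions, and hence by $\NE(M)$. By the mass distribution principle, every set of positive $\nu_M$-measure has dimension at least $1/2$.

\medskip

{\em Step 5: conclusion.} There are a closed arc $J$ not containing the vertical direction, and a set $B'$ of positive measure, such that $\nu_M(J)>0$ for $M\in B'$. The flow $a_t$ is ergodic. So for almost every $M$ and almost every rotation $r$, we have $a_trM\in B'$ for arbitrarily large $t$. At these times $\NE(M)\cap(a_tr)^{-1}J$ has dimension at least $1/2$. The arcs $(a_tr)^{-1}J$ shrink to the preimage under $r$ of the horizontal direction, and these preimages are dense. The theorem follows.
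\end{proof}

\section{Submanifolds of rank at least two}\label{sec:higher}
\subsection{Statement of a filling result}
In this section $\Mm$ has rank at least two, and we do not normalize the area. Let $\Sc$ be the space of triples $y=(M,D,Y)$, where $M\in\Mm$, $D$ is a horizontal cylinder oriented to the right, and $Y$ is a minimal component of the horizontal direction. In period coordinates, $\Sc$ lies in the hyperplane $\Im\,\hol(D)=0$. We equip it with the Lebesgue measure $\sigma$ such that $d\vol=d\sigma\, d(\Im\,\hol(D))$. When the triples are rotated by an angle $\theta$, the product of $\vol$ and the counting measure becomes $\ell(D)\,d\theta\,d\sigma$. Note that $a_t$ multiplies $\sigma$ by $e^{-t}$.

By (F2) and Lemma~\ref{lm:nonper}, $\sigma$ is not zero. Hence we can fix $L$ such that the set $\Sc_0$ of triples satisfying the following conditions has positive measure:
\begin{itemize}
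\item[$\bullet$] $M$ is generic, $1/2\leq|M|\leq1$, and $1\leq\ell(D)\leq2$,
\item[$\bullet$] $|D|\geq1/L$ and $|Y|\geq1/L$,
\item[$\bullet$] all horizontal saddle connections have length at most $L$.
\end{itemize}
The constants $c$ may now depend on $L$. Our goal is to show that $Y$ is nearly filled by parallel cylinders.

\begin{Proposition}\label{prop:fill}
There is $A>0$ with the following property. For every small $\delta>0$, and every $y\in\Sc_0$ outside a set of measure at most $c\delta$, the surface $M$ carries a node $(C,E)$ such that
\begin{equation}\label{eq:fill}
E\subset Y,\quad |Y\setminus E|\leq\delta,\quad \ell(C)\leq\exp(\delta^{-A}),\quad |\hol(C)\times\hol(D)|\geq\exp(-\delta^{-A}).
\end{equation}
\end{Proposition}

\begin{Corollary}\label{cor:higher}
The surfaces carrying an admissible walk have positive measure in $\Mm_1$.
\end{Corollary}
\begin{proof}
By the Borel--Cantelli lemma, for almost every $y\in\Sc_0$ and all large $k$, there is a node $(C_k,E_k)$ satisfying \eqref{eq:fill} with $\delta=k^{-2}$. Since $Y$ is disjoint from $D$, we have $0<|Y|<|M|$. Thus
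$$
(D,Y),\ (C_k,E_k),\ (D,Y),\ (C_{k+1},E_{k+1}),\ \dots
$$
is an admissible walk on any rotation of $M$ rescaled to unit area.
\end{proof}

To prove the proposition, we will stretch cylinders that appear at $N$ different times along the orbit $a_tM$. Applied to the triples for which \eqref{eq:fill} fails, the $N$ stretching maps will have disjoint images, and this bounds the measure of those triples.

\subsection{Volume estimates}
\begin{Lemma}\label{lm:vol}
\hfill
\begin{itemize}
\item[(a)] For $\Theta\geq1$, the triples with $|M|\leq\Theta$ and $1\leq\ell(D)\leq2\Theta$ have measure at most $c\,\Theta^{d+1}$.
\item[(b)] There is $t_0$ such that, for $t\geq t_0$ and $\delta>0$, the set $Z$ of $y\in\Sc_0$ for which $a_tM$ has a non-horizontal saddle connection of length at most $\delta$ satisfies $\sigma(Z)\leq c\delta^2$.
\end{itemize}
\end{Lemma}
\begin{proof}
By (F1), a surface of area $\alpha$ has on average $c\,\Theta^2/\alpha$ cylinders of circumference at most $2\Theta$. Integrating against $\alpha^{d-1}d\alpha$ over $(0,\Theta]$ gives (a).

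For (b), note that $\sigma(a_tZ)=e^{-t}\sigma(Z)$, and that $e^{-t}\leq\ell(D)\leq2e^{-t}$ on $a_tZ$. So the rotations of the triples in $a_tZ$ have measure at least $e^{-2t}\sigma(Z)$. The underlying surfaces have two non-parallel saddle connections of lengths at most $2e^{-t}$ and $\delta$. By (F5), they form a set of volume at most $ce^{-2t}\delta^2$. If $t$ is large, $D$ has modulus greater than $1$ on $a_tM$. Cylinders of modulus greater than $1$ are pairwise disjoint, so each surface underlies a bounded number of these triples. This proves (b).
\end{proof}

\subsection{Cylinders at thick times}
Consider a non-horizontal closed geodesic on a surface of $\Mm$. The return time of the horizontal flow to this geodesic is locally constant, except at the points whose trajectory hits a singularity before returning. Hence it takes at most $n$ values, where $n$ depends only on the stratum. For small $\delta>0$, set
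$$
K=3n+3,\qquad \Theta=\delta^{-K-3},\qquad t_i=i\,(2K+10)\log(1/\delta)\quad(i\geq1).
$$
Let $\Sc_i$ be the set of $y\in\Sc_0$ such that $a_tM$ has no non-horizontal saddle connection shorter than $\delta$ whenever $|t-t_i|\leq K\log(1/\delta)$. Applying Lemma~\ref{lm:vol}(b) at integer times, we get
\begin{equation}\label{eq:thick}
\sigma(\Sc_0\setminus\Sc_i)\leq c\delta^2\log(1/\delta)\leq\delta .
\end{equation}

\begin{Lemma}\label{lm:cyl}
If $y\in\Sc_i$, there is a cylinder $C\subset Y$ with the following properties on the surface $a_{t_i}M$.
\begin{itemize}
\item[(a)] $\ell(C)\leq c$ and $|C|\geq1/c$.
\item[(b)] Every cylinder parallel to $C$ has holonomy $(h,v)$ with $\delta^3\leq|h|\leq c$ and $\delta^3\leq|v|\leq c$.
\item[(c)] Every horizontal segment in $Y$ of length at least $\delta^{-K-1}$ has a proportion at least $\delta^{K+1}$ of its length in $C$.
\end{itemize}
\end{Lemma}
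\begin{proof}
The metric completion of $Y$ has horizontal boundary, and its upper and lower boundaries have equal total length. Glue them by a piecewise translation with a bounded number of pieces, and mark the endpoints of the pieces. We get a closed connected translation surface, to which we apply (F2). The height of the resulting cylinder is bounded below, while the seams have length at most $Le^{-t_i}$. So this cylinder avoids the seams and lies in $Y$. This gives (a). Since $Y$ is minimal, $C$ is not horizontal.

Since $M$ is generic, (F4) bounds the circumferences of the cylinders parallel to $C$. If $|h|$ or $|v|$ were smaller than $\delta^3$, the cylinder would have circumference less than $\delta$ at one of the times $t_i\pm\frac32\log(1/\delta)$. This is excluded, and (b) follows.

For (c), let $\gamma$ be the central closed geodesic of $C$. We claim that all return times to $\gamma$ are at most $\delta^{-K}$. The smallest one is at most $\delta^{-3}$, because $|M|\leq1$ and the vertical period of $\gamma$ is at least $\delta^3$. If the claim fails, there is $j\in\{1,\dots,n\}$ such that no return time lies in $(R_1,R_2]$, where $R_1=\delta^{-3j}$ and $R_2=\delta^{-3j-3}$.

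Let $J\subset\gamma$ be a maximal arc on which the return time exceeds $R_2$, apart from finitely many points. Its vertical component is at most $1/R_2$, by area. The return times just outside $J$ are at most $R_1$. So the trajectories of both endpoints of $J$ hit a singularity within time $R_1$. Take two consecutive points of the closure of $J$ with this property. The open arc between them sweeps, in time $R_1$, a parallelogram with no singularity inside and with a singularity on each horizontal side. This gives a non-horizontal saddle connection with vertical component at most $1/R_2$ and horizontal component at most $R_1+c$. At time $t_i+\frac12\log(R_1R_2)$, its length is at most $3\sqrt{R_1/R_2}=3\delta^{3/2}<\delta$. This contradiction proves the claim.

By minimality, every regular leaf in $Y$ is a concatenation of return segments. Each passage through $\gamma$ crosses $C$, whose horizontal width $|C|/|v|$ is bounded below. This gives (c).
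\end{proof}

\subsection{Stretching}
For $y\in\Sc_i$, choose the cylinder $C$ of Lemma~\ref{lm:cyl} measurably. In every cylinder parallel to $C$, apply the linear map that fixes $\hol(C)$ and multiplies horizontal vectors by $\Theta$. By (F3), the new surface is in $\Mm$. It comes with a piecewise affine homeomorphism from $M$, which preserves the horizontal foliation and its transverse measure, and which multiplies horizontal lengths by factors in $[1,\Theta]$. The images of $D$ and $Y$ are therefore a horizontal cylinder and a minimal component. We have defined a map $\Phi_i:\Sc_i\to\Sc$, whose image lies in the set of Lemma~\ref{lm:vol}(a).

\begin{Lemma}\label{lm:jac}
For every measurable $Z\subset\Sc_i$, we have $\sigma(Z)\leq c\,\sigma(\Phi_i(Z))$.
\end{Lemma}
\begin{proof}
Partition $\Sc_i$ into countably many pieces, each in a period chart, on which the stretched cylinders have fixed core curves $\gamma_j$ and fixed cross curves. Discard the pieces of measure zero. On a piece, $\Phi_i$ does not change the imaginary parts of the periods. It adds to the real parts the class $(\Theta-1)\zeta$, where $\zeta=\sum_j\omega_j\gamma_j^*$. Here $\gamma_j^*$ is dual to $\gamma_j$, and $\omega_j$ is the horizontal width of the $j$-th cylinder, a rational function of the periods.

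The function $\zeta$ takes values in $T=V\cap\mathrm{span}(\gamma_j^*)$. Adding an element of $T$ to the real parts adds the same element to $\zeta$. So the differential of $\zeta$ is a projection onto $T$, and the Jacobian of $\Phi_i$ is $\Theta^{\dim T}\geq1$.

It remains to bound the multiplicity of $\Phi_i$. We recover $y$ from $\Phi_i(y)$ once we know the image of $C$. At time $t_i$, this image has circumference at most $c$ and area at least $\Theta/c$. Its modulus exceeds $1$, so there are boundedly many possibilities.
\end{proof}

\begin{Lemma}\label{lm:two}
Let $i<i'\leq N$, $y=(M,D,Y)\in\Sc_i$ and $y'\in\Sc_{i'}$. If $\Phi_i(y)=\Phi_{i'}(y')$, then $M$ carries a node $(C'',E)$ with
$$
E\subset Y,\quad |Y\setminus E|\leq\delta,\quad \ell(C'')\leq e^{2t_N},\quad |\hol(C'')\times\hol(D)|\geq e^{-2t_N}.
$$
\end{Lemma}
\begin{proof}
Apply $a_{t_i}$ to all the surfaces involved. Let $\widehat M$ be the common stretched surface, and let $\widehat Y$ be its marked minimal component. Let $C$ be the cylinder chosen for $y$, and let $\psi:\widehat M\to M$ be the inverse of the stretching. In flat coordinates $(\mathrm{x},\mathrm{y})$, the map $\psi$ has the form $(F(\mathrm{x},\mathrm{y}),\mathrm{y})$. By Lemma~\ref{lm:cyl}(b),
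$$
1/\Theta\leq\partial_{\mathrm x}F\leq1,\qquad|\partial_{\mathrm y}F|\leq\kappa:=c\delta^{-3}.
$$
Let $C'_j$ be the cylinders of $\widehat M$ that were stretched by $\Phi_{i'}$, and let $(h_j,v_j)$ be their holonomies. Since $e^{t_{i'}-t_i}\geq\delta^{-2K-10}$, Lemma~\ref{lm:cyl}(b) applied to $y'$ gives
\begin{equation}\label{eq:hv}
|h_j|/\Theta\geq\delta^{-K-4},\qquad \kappa|v_j|<1,\qquad |h_jv_j|\leq c .
\end{equation}
Let $P$ be the set of points of $\widehat Y$ that lie in some $C'_j$, at horizontal distance greater than $2|h_j|$ from both of its boundaries. If $C'_j$ meets $\widehat Y$ without being contained in it, then it is crossed by a horizontal saddle connection. Its horizontal width is then at most $\Theta L<4|h_j|$. So the cylinders that meet $P$ are contained in $\widehat Y$.

\medskip

{\em The set $\psi(P)$ is covered by parallel closed geodesics.} Let $p=(\mathrm{x}_0,\mathrm{y}_0)\in P\cap C'_j$, and lift $C'_j$ to a strip invariant under translation by $(h_j,v_j)$. We may assume $h_j,v_j>0$, the other cases being symmetric. We have $F(\mathrm{x}+h_j,\mathrm{y}+v_j)=F(\mathrm{x},\mathrm{y})+h'_j$ for a constant $h'_j$, and $0<h'_j\leq h_j+1$ by \eqref{eq:hv}.

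The rectangle $[\mathrm{x}_0-h_j,\mathrm{x}_0+2h_j]\times[\mathrm{y}_0,\mathrm{y}_0+v_j]$ lies in the strip. Since $\kappa v_j<h_j/\Theta$, we have $F<F(p)$ on its left side, and $F>F(p)+h'_j$ on its right side. Its image therefore contains the straight segment from $\psi(p)$ to $\psi(p)+(h'_j,v_j)$. This segment projects to a closed geodesic contained in $\psi(C'_j)\subset Y$.

The core curves of the $C'_j$ are $\Mm$-parallel, because the surface of $y'$ is generic. The stretchings are paths in $\Mm$, so all these closed geodesics of $M$ are parallel. Let $E$ be the union of the cylinders containing them. A horizontal saddle connection that meets one of these cylinders meets all of its closed geodesics. Hence $\psi(P)\subset E\subset Y$.

\medskip

{\em The set $\psi(P)$ nearly fills $Y$.} Let $Q=\widehat Y\setminus P$. The part of $\widehat Y$ outside the $C'_j$ was not stretched by $\Phi_{i'}$, so it has area at most $1$. The part of $Q$ in $C'_j$ has area at most $4|h_jv_j|$. Thus $|Q|\leq c$. In particular $P\neq\varnothing$, since $|\widehat Y|\geq\Theta/c$.

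By minimality, $Q$ is, up to a null set, a union of maximal horizontal segments ending on the boundary of $P$. Each of them has length at least $2|h_j|$ for some $j$. By \eqref{eq:hv}, their images under $\psi$ have length at least $\delta^{-K-1}$. Lemma~\ref{lm:cyl}(c) now gives
$$
|Y\setminus E|\leq|\psi(Q)|\leq\delta^{-K-1}|\psi(Q)\cap C|=\delta^{-K-1}\,\Theta^{-1}|Q\cap\psi^{-1}(C)|\leq c\delta^2\leq\delta .
$$

Finally, let $C''$ be one of the cylinders of $E$. Once we undo $a_{t_i}$, its circumference is at most $ce^{t_{i'}}$, and its vertical period is at least $\delta^3e^{-t_{i'}}$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fill}}
\begin{proof}
Take $N=\lceil\Theta^{d+1}/\delta\rceil$. Then $2t_N\leq\delta^{-A}$ for some $A$ independent of $\delta$. Let $Z$ be the set of $y\in\Sc_0$ which carry no node satisfying \eqref{eq:fill}. By Lemma~\ref{lm:two}, the sets $\Phi_i(Z\cap\Sc_i)$, $1\leq i\leq N$, are pairwise disjoint. Using \eqref{eq:thick}, Lemma~\ref{lm:jac} and Lemma~\ref{lm:vol}(a), we get
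$$
N(\sigma(Z)-\delta)\leq\sum_{i=1}^N\sigma(Z\cap\Sc_i)\leq c\sum_{i=1}^N\sigma(\Phi_i(Z\cap\Sc_i))\leq c\,\Theta^{d+1}.
$$
Hence $\sigma(Z)\leq c\delta$.
\end{proof}

\section{Submanifolds of rank one}\label{sec:rankone}
\subsection{Cylinder decompositions}
In this section $\Mm$ has rank one. Parallel cylinders are then always $\Mm$-parallel, so (F4) applies to them. We recall three more facts.
\begin{itemize}
\item[(R1)] (\cite{Wr}) The direction of any cylinder on a surface of $\Mm$ is periodic.
\item[(R2)] (\cite[Lem.~2.5 and Th.~3.1]{Ng}) Let $M\in\Mm$ be generic and horizontally periodic, with core curves $\gamma_1,\dots,\gamma_k$. The hyperplane $V_h=\{b\in V: b(\gamma_1)=0\}$ consists of classes of the form $\sum b_i\gamma_i^*$. As a subspace of $\R^k$, it belongs to a finite family depending only on $\Mm$.
\item[(R3)] (\cite[Lem.~4.1]{Ng}) For each $\kappa$ there is $\eps>0$ with the following property. If $M\in\Mm_1$ has a horizontal cylinder of circumference at most $\kappa$, then every cycle of horizontal cylinders has total height at least $\eps$.
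\end{itemize}
A {\em cycle} is a cyclic sequence of cylinders in which the top of each one shares a saddle connection with the bottom of the next. In \cite{Ng}, (R3) is stated for stable cylinder decompositions, which include those of generic surfaces. The general case follows by approximation. Indeed, a cycle carries a closed curve transverse to the horizontal direction, and this curve persists on nearby generic surfaces with nearly the same vertical period.

In (R2), the products of Dehn twists that lie in $V_h$ form a lattice $\Lambda_h\subset V_h$. To see this, let $b$ be the class of heights of a surface of $\Mm$ with the same cylinder diagram. The closure of its $u_s$-orbit is a rational torus of twists, contained in $\Mm$. So $b$ lies in a rational subspace of $V_h$. As $b$ ranges over an open subset of $V_h$, the space $V_h$ is itself rational.

\subsection{The separating case}
\begin{Proposition}\label{prop:sep}
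If $\Mm$ is separating, the surfaces carrying an admissible walk have positive measure in $\Mm_1$.
\end{Proposition}
\begin{proof}
{\em Step 1: a family of doubly periodic surfaces.} Let $M_n,E_n,E'_n$ be as in Definition~\ref{def:sep}. Cylinders persist under small deformations, and parallel ones remain parallel. By (R1) and (F4), we may therefore assume that the $M_n$ are generic.

The horizontal and vertical saddle connections cut $M_n$ into rectangles. By (R3), a vertical closed geodesic of bounded length crosses a bounded number of horizontal cylinders, counted with multiplicity. So the number of rectangles is bounded. Passing to a subsequence, we may assume that the following are independent of $n$: the gluing pattern of the rectangles, the indices of the cylinders in $E_n$ and $E'_n$, the space $V_h$ of (R2), and its vertical analogue $V_v$.

For $a\in V_v$ and $b\in V_h$ with positive coordinates, let $M(a,b)$ be the surface with this gluing pattern, whose vertical cylinders have widths $a$ and whose horizontal cylinders have heights $b$. Its periods are $a+\imath b$, and it lies in $\Mm$. Write $M_n=M(a_n,b_n)$. The widths and heights are bounded by the circumferences, so we may assume that $(a_n,b_n)$ tends to some $(a_0,b_0)$.

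Fix a horizontal core curve $\gamma_h$ and a vertical core curve $\gamma_v$. As the rank is one, the area of $M(a,b)$ is a constant multiple of $a(\gamma_h)\,b(\gamma_v)$. Let $\Ac$ be the set of positive $a\in V_v$ with $a(\gamma_h)=a_0(\gamma_h)$. Let $\Bc$ be the set of positive $b\in V_h$ with $b(\gamma_v)=b_0(\gamma_v)$. These are bounded convex sets of dimension $d-2$, whose closures contain $a_0$ and $b_0$ respectively. The surfaces $gM(a,b)$, with $(g,a,b)\in G\times\Ac\times\Bc$, form an open subset of $\Mm_1$. In these coordinates, $\mu$ is a multiple of the product of the Haar and Lebesgue measures.

Each $M(a,b)$ has a horizontal node $(C_h,E)$ and a vertical node $(C_v,E')$, where $E$ and $E'$ have the same indices as $E_n$ and $E'_n$. The area $|E\triangle E'|$ is a bilinear function of $(a,b)$ that vanishes at $(a_0,b_0)$. Hence
\begin{equation}\label{eq:exch}
|E\triangle E'|\leq c\,(|a-a_0|+|b-b_0|).
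\end{equation}
Moreover, $|E|$ tends to a limit in $(0,1)$ as $(a,b)\to(a_0,b_0)$.

\medskip

{\em Step 2: twisting.} Call $b\in\Bc$ {\em $\eta$-Diophantine} if $|\langle\xi,b\rangle|\geq\eta|\xi|^{-d}$ for all non-zero $\xi$ in the lattice dual to $\Lambda_h$. The other $b$ have measure at most $c\eta$. If $b$ is $\eta$-Diophantine and $\eta,\delta\leq1/2$, the segment $\{sb:|s|\leq(\eta\delta)^{-c}\}$ is $\delta$-dense in $V_h/\Lambda_h$.

The surface $u_sM(a,b)$ is determined by $b$ and by the class of $a+sb$ in the torus $(a_0+V_h)/\Lambda_h$. The set $\Ac$ is open in a hyperplane of $a_0+V_h$ transverse to $b$. By convexity, it contains a ball of radius $\delta/c$ within distance $\delta$ of $a_0$. Thus, if $b$ is $\eta$-Diophantine, there is $s$ such that
\begin{equation}\label{eq:twist}
|s|\leq(\eta\delta)^{-c},\qquad u_sM(a,b)=M(a',b),\qquad a'\in\Ac,\qquad|a'-a_0|\leq\delta .
\end{equation}
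This identification preserves the horizontal node. The same statements hold with the two directions exchanged.

The surfaces $hM(a,b)$ such that $\|h\|\leq2$, and such that $a$ or $b$ is not $R^{-3}$-Diophantine, have measure at most $cR^{-3}$. The ball $\{\|g\|\leq R\}$ is covered by $cR^2$ translates of $\{\|h\|\leq2\}$. By the Borel--Cantelli lemma, almost every $M$ has the following property: for all large $R$, if $gM=M(a,b)$ with $\|g\|\leq R$, then $a$ and $b$ are $(2R)^{-3}$-Diophantine.

\medskip

{\em Step 3: the walk.} Let $M$ have this property and satisfy $g_1M=M(a,b)$ for some $g_1,a,b$. Such surfaces have positive measure. Apply \eqref{eq:twist} alternately in the horizontal and vertical directions, with $\delta=4^{-k}$ at step $k$. We obtain $g_k\in G$ such that
$$
g_kM=M(a^{(k)},b^{(k)}),\qquad|a^{(k)}-a_0|+|b^{(k)}-b_0|\leq c\,4^{-k},\qquad\|g_{k+1}\|\leq(4^k\|g_k\|)^c .
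$$
Here the constants may depend on $M$. It follows that $\log\|g_k\|\leq c^k$.

The two nodes of $g_kM$ define an edge on $M$, and consecutive edges share a node. The cross product of the two holonomies does not depend on $k$, up to sign. By \eqref{eq:exch}, the sets of the $k$-th edge differ by an area at most $c4^{-k}$.

Now walk along these edges, going back and forth $2^k$ times on the $k$-th edge before moving on. The symmetric differences have sum at most $c\sum2^{-k}$, so (W1) holds. The $k$-th edge is reached after at least $2^{k-1}$ steps, and its nodes have length at most $\exp(c^k)$, so (W2) holds.
\end{proof}

\subsection{The non-separating case}
The following argument is a variant of Masur's criterion \cite{Ma}.

\begin{Proposition}\label{prop:nonsep}
If $\Mm$ is not separating, every minimal direction on every $M\in\Mm_1$ is uniquely ergodic.
\end{Proposition}
\begin{proof}
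Assume that the horizontal direction of $M$ is minimal, and let $\kappa$ be the constant of (F2). For each cylinder direction, consider the set of $t\geq0$ such that some cylinder in this direction has circumference at most $\kappa$ on $a_tM$. These sets are compact, because no cylinder is horizontal. They form a locally finite cover of $[0,\infty)$. By connectedness, there are times $t_n\to\infty$ at which $a_{t_n}M$ has two non-parallel cylinders of circumference at most $\kappa$.

Their directions are periodic by (R1). A core curve of the second cylinder crosses a cycle of cylinders parallel to the first. So, by (R3), the cross product of their holonomies is bounded below. Hence there is a bounded sequence $h_n\in G$ such that $M_n=h_na_{t_n}M$ is doubly periodic. By (F4), all horizontal and vertical circumferences of $M_n$ are bounded above and below. Pass to a subsequence along which the heights of the cylinders converge, and call a cylinder {\em thick} if the limit is positive. In each of the two directions, the thick cylinders have total area tending to $1$.

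\medskip

{\em Ergodicity.} Suppose that $E\subset M$ is invariant, with $0<|E|<1$. On $a_{t_n}M$, the function $1_E$ is invariant under the horizontal flow. It is also asymptotically invariant in $L^2$ under the vertical flow for bounded times, since these correspond to times $O(e^{-t_n})$ on $M$.

On a thick cylinder of $M_n$, the function $1_E$ is thus asymptotically invariant under small translations in two uniformly transverse directions. After extracting a subsequence, it converges there in $L^2$ to a constant, which is $0$ or $1$. Let $E_n$ and $E'_n$ be the unions of the thick horizontal, respectively vertical, cylinders on which this constant is $1$. Then $|E\triangle E_n|\to0$ and $|E\triangle E'_n|\to0$. So $\Mm$ is separating, a contradiction.

\medskip

{\em Unique ergodicity.} Let $\nu$ be an ergodic invariant probability measure, and let $p$ be a generic point for $\nu$. Fix a large constant $\ell$, and consider the orbit segment of $p$ of length $\ell e^{t_n}$ in $M$. On $M_n$ it has length comparable to $\ell$, so it crosses a cycle of horizontal cylinders or a cycle of vertical cylinders. By (R3), it crosses a cylinder whose height is bounded below.

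Therefore, in $M$, a subsegment of length $e^{t_n}/c$ is the middle line of an embedded rectangle of height $e^{-t_n}/c$. Let $f$ be a continuous function on $M$. Its average over the subsegment tends to $\int f\,d\nu$, because $p$ is generic. Its average over the rectangle has the same limit, by uniform continuity. But the area of the rectangle is bounded below, so by the mean ergodic theorem this limit is the integral of $f$ for the area measure. Thus $\nu$ is the area measure.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
In case (a), the hypothesis of Theorem~\ref{thm:crit} holds by Corollary~\ref{cor:higher} or by Proposition~\ref{prop:sep}. This gives the lower bound, and the upper bound is \eqref{eq:masur}. Case (b) is Proposition~\ref{prop:nonsep}.
\end{proof}

\appendix
\section{Interval exchange transformations}
Let $\pi$ be an irreducible permutation of $p$ letters. The interval exchanges $T_{\pi,x}$ of $[0,1)$ are parametrized by the length vector $x$ in a simplex of dimension $p-1$. For hyperelliptic Rauzy classes, the following bound is due to \cite{AC,CM}, where it is also shown to be sharp.

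\begin{Theorem}
If the suspensions of $\pi$ have genus at least two, then the set of $x$ such that $T_{\pi,x}$ is minimal and not ergodic for the Lebesgue measure has Hausdorff dimension at least $p-3/2$.
\end{Theorem}
\begin{proof}
We allow $x$ to range over $\R_{>0}^p$. Veech's suspension data $(x,\tau)$ are period coordinates on an open subset of a stratum, possibly with marked points \cite{Ve82}. For small $s$, the map $T_{\pi,x+s\tau}$ is a first return map of the vertical flow on the image of the surface $(x,\tau)$ under $u_s$. Marked points affect only countably many directions.

By Theorem~\ref{thm:main}(a), for almost every $(x,\tau)$, the set of small $s$ such that $T_{\pi,x+s\tau}$ is minimal and not ergodic has dimension $1/2$. Fix a typical $\tau$. By Marstrand's slicing inequality (see \cite[Ch.~7]{Fa}), the corresponding subset of $\R^p_{>0}$ has dimension at least $(p-1)+1/2$. This subset is a cone, so its intersection with the simplex has dimension at least $p-3/2$.
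\end{proof}

\section{Strata of quadratic differentials}
Consider a component of a stratum of quadratic differentials in genus $g$ that are not squares, have at most simple poles, and have $k$ singularities of odd order. Their orientation double covers form an affine invariant submanifold $\Mm$ of rank $g-1+k/2$. This rank is at least two, except for the strata $\mathcal{Q}(-1^4)$, $\mathcal{Q}(2,-1^2)$ and $\mathcal{Q}(2,2)$.

\begin{Theorem}
Outside these three strata, for almost every quadratic differential $q$ in the component, the set of $\theta$ such that the horizontal foliation of $e^{\imath\theta}q$ is minimal and not ergodic has Hausdorff dimension $1/2$.
\end{Theorem}
\begin{proof}
The upper bound is in \cite{Ma}. For the lower bound, let $\iota$ be the covering involution, which permutes the components of each direction. In the walk of Corollary~\ref{cor:higher}, replace $Y$ by $Y\cup\iota Y$ and $E_k$ by $E_k\cup\iota E_k$. The symmetric differences at most double, and $Y\cup\iota Y$ is disjoint from $D$. So the new walk is admissible, and its sets are $\iota$-invariant.

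In the proof of Theorem~\ref{thm:crit}, the random edges have the same laws as those of this walk. Their sets are therefore $\iota$-invariant, and so is the limit set $E$. It descends to a set that is saturated by the foliation of the quadratic differential, and whose area is neither zero nor full. The rest of the proof is unchanged.
\end{proof}

\end{document}
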